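\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\NC{\mathrm{NC}}
\def\F{\mathbb F}
\def\Dec{\mathrm{Dec}}
\def\Sim{\mathrm{Sim}}
\def\Ent{\mathsf H}

\title{Complete One-Way Functions with Constant Input Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Applebaum, Ishai and Kushilevitz showed that any one-way function in $\NC^1$ yields
one in which every output bit depends on a constant number of input bits. One-way
functions in which every input bit also influences a constant number of output bits
have been known only from specific assumptions, such as the hardness of decoding
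random linear codes. We obtain them from any one-way function in $\NC^1$ or in
logarithmic space. Our function is one step of a two-dimensional cellular automaton
whose rule may vary from cell to cell, applied to a uniformly random configuration.
We present one such function that is complete for one-way functions in $\NC^0$.
We also obtain non-uniform pseudorandom generators and public-key encryption with
the same locality from the corresponding general assumptions.
\end{abstract}

\section{Introduction}

A complete problem lets one replace a whole class of computations by a single object,
and the simpler the object, the more one learns about the class. For one-way functions,
the first complete object was Levin's universal function \cite{Lev87}. Levin later found
a combinatorial one, based on tilings \cite{Lev03}, and Kojevnikov and Nikolenko found
two more, based on string rewriting and on Post correspondence \cite{KN08}.

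These constructions share one idea. A local rule is made deterministic in the forward
direction and left ambiguous in the backward direction. The program is a part of the
random input, and the data are coded so that a random string stands for a random
argument. Most inputs may then compute nothing of interest. It is enough that a
noticeable fraction of them, recognizable from the output, carry a hard computation.

The rules in \cite{Lev03,KN08} are local, but they are applied for polynomially many
steps. It is natural to ask whether \emph{one} parallel step is enough. In one step,
every output bit sees a constant number of input bits (constant \emph{output locality},
the class $\NC^0$), and every input bit is seen by a constant number of output bits
(constant \emph{input locality}).

The first condition is well understood. Applebaum, Ishai and Kushilevitz \cite{AIK06}
used randomized encodings \cite{IK00} to compile any one-way function in $\NC^1$ or in
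logarithmic space into one of output locality $4$. The input locality of the result is
unbounded. The same authors then studied constant input locality \cite{AIK09}. They
obtained one-way functions and pseudorandom generators from the hardness of decoding
random linear codes, and public-key encryption from the McEliece assumption. In
\cite{AIK10} they implemented the code-based one-way functions and generators on
two-dimensional cellular automata. Other candidates rest on the conjectured hardness
of expander-based or random local functions \cite{Gol00,AIK18}. Bounded fan-out has
also become relevant to constant-depth quantum circuits, where an encoding for dense
linear maps has recently been used \cite{Ghe26}.

All these results need a hard problem of a special shape. There is a reason for this:
not every function in $\NC^0$ has a randomized encoding of constant input locality
\cite{AIK09}, so the method of \cite{AIK06} cannot work. As far as we know, it has
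remained open whether constant input locality follows from a general assumption,
or even from the hardness of factoring.

In this work we settle this question. Every one-way function of constant output
locality can be compiled into a one-way function of constant input and output locality,
and even into one step of a cellular automaton in the plane (Theorems~\ref{thm:weak}
and~\ref{thm:complete}). Thus the assumption that is trivially necessary is also
sufficient. We also treat pseudorandom generators and public-key encryption
(Theorems~\ref{thm:prg} and~\ref{thm:pke}).

We avoid the obstacle of \cite{AIK09} in a way that resembles the idea described above. The
argument of the original function does not appear in our input at all: each of its bits
is the majority of many input bits. The input also contains a random matrix, which
plays the role of the program and is suitable with constant probability. The main new
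device lets a bit that is stored nowhere, and that stays secret, choose between two
long strings.

\section{Local and planar functions}\label{sec:defs}

Arithmetic on bits is over $\F_2$, and $U$ denotes a fresh uniform string of the
appropriate length. We consider families of functions indexed by a security parameter
$\lambda$, with input and output lengths polynomial in $\lambda$, and usually omit the
index. Adversaries are circuits of polynomial size. A family $f$ is \emph{one-way} if
every adversary finds a preimage of $f(U)$ with negligible probability. It is
\emph{weakly one-way} if there is a polynomial $p$ such that every adversary fails with
probability at least $1/p(\lambda)$ for all large $\lambda$.

A function has \emph{output locality} $d$ if every output bit depends on at most $d$
input bits, and \emph{input locality} $d$ if every input bit influences at most $d$
output bits. A function of constant output locality is described by listing, for each
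output, the inputs it reads and its truth table. A family is \emph{uniform} if this
description can be computed in time polynomial in $\lambda$.

\begin{definition}
A family is \emph{planar} if there is a constant $c$ such that the input and output
bits of each member can be placed in the cells of a square grid of polynomial side,
with at most $c$ inputs and $c$ outputs per cell, so that every output depends only on
inputs at $\ell_\infty$-distance at most $c$. For a uniform planar family, the placement
must be computable in polynomial time as well.
\end{definition}

A planar family has input and output locality at most $c(2c+1)^2$. Merge the cells into
$c\times c$ blocks and pad the blocks with unused inputs and constant outputs, which does
not affect one-wayness. The function then becomes one step of a cellular automaton over
the alphabet $\{0,1\}^{c^3}$, in which a cell looks at itself and its eight neighbours.
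Each cell uses a rule from a fixed finite list, chosen according to its position.

We use the following known results. In the first three, uniformity is preserved.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item \textup{\cite{AIK06}} If there is a one-way function computable in $\NC^1$ or in
logarithmic space, then there is one of output locality $4$.
\item \textup{\cite{HRV13,AIK06}} If there is a one-way function in $\NC^1$, then there is
a pseudorandom generator of output locality $4$.
\item \textup{\cite{Yao82}, see \cite{Gol01}} If every adversary fails to invert $g$ with
probability at least $1/4$ for all large $\lambda$, then the product of $\lambda$ copies
of $g$ on independent inputs is one-way.
\item \textup{(Leftover hash lemma \cite{HILL99})} Let $X$ be a binary string whose
min-entropy, given any value of $Z$, is at least $k$. Let $\Lambda$ be a uniform binary
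matrix with $\ell$ rows. Then $(\Lambda,\Lambda X,Z)$ is within statistical distance
$2^{-(k-\ell)/2}$ of $(\Lambda,U,Z)$.
\end{enumerate}
\end{proposition}

\section{Labels for a function of constant output locality}\label{sec:labels}

Before giving the construction, we recall how to separate the inputs of a local function
from each other. The next lemma is a standard private simultaneous messages protocol in
the sense of \cite{FKN94}, applied to each output bit. We include a proof because we need
to know where its randomness is used.

Fix a constant $d\ge1$ and a function $f:\{0,1\}^n\to\{0,1\}^m$ of output locality $d$.
By adding unused inputs and constant outputs we may assume that
$m\ge n\ge\max(\lambda,d)$ and that every output reads exactly $d$ inputs. Put
$$T=d(2^d+1)m\ \ge\ 3n,$$
and split $\{1,\ldots,T\}$ into $m$ \emph{groups} of $d(2^d+1)$ consecutive indices.

\begin{lemma}\label{lem:labels}
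One can assign to every $t\le T$ an \emph{owner} $o(t)\in\{1,\ldots,n\}$ and two bits
$L_t^0,L_t^1$, called \emph{labels}, that are functions of a string
$\rho=(\rho_1,\ldots,\rho_m)$, with the following properties.
\begin{enumerate}
\item Each $\rho_k$ has constant length, and the labels in group $k$ depend only on $\rho_k$.
\item Let $L(x,\rho)=\bigl(L_t^{x_{o(t)}}\bigr)_{t\le T}$. A polynomial-time algorithm computes
$f(x)$ from $L(x,\rho)$, for all $x$ and $\rho$.
\item A polynomial-time randomized algorithm, given $f(x)$, samples exactly the distribution
of $L(x,\rho)$ for uniform $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one output, say $\varphi(x_1,\ldots,x_d)$. Its block of $\rho$ consists of
$r\in\F_2^d$, bits $\pi_{i,v}$ for $i\le d$ and $v\in\F_2^d$, and bits $\mu_{i,v}$ for $i<d$
and $v\in\F_2^d$. Define $\mu_{d,v}$ by $\sum_{i\le d}\mu_{i,v}=\varphi(v+r)$. The variable $x_i$
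owns $2^d+1$ indices of the group, and its labels for the value $x_i=b$ are
$$b+r_i\qquad\text{and}\qquad (b+r_i+v_i)\,\pi_{i,v}+\mu_{i,v}\quad(v\in\F_2^d).$$
The selected labels of the first kind form the uniform vector $y=(x_1,\ldots,x_d)+r$.
Given $r$, the $d$-tuples of selected labels for different $v$ are independent. For $v=y$
the tuple is $(\mu_{i,v})_i$, which is uniform subject to having sum $\varphi(x_1,\ldots,x_d)$.
For $v\ne y$ some $\pi_{i,v}$ has coefficient $1$, so the tuple is uniform in $\F_2^d$.
This gives both algorithms.
\end{proof}

Every bit of $\rho$ now influences a constant number of labels. The remaining difficulty
is that $x_i$ has to select one label out of each of many pairs.

\section{A one-way function based on majority}\label{sec:grid}

We first describe the idea for a single bit $x_i$. Its labels form two strings, one for
each value $b$. We share each of them among $K$ positions so that almost every majority of
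the positions can recover it, while a minority learns nothing. For this we use syndrome
coding, as for the wire-tap channel \cite{OW84}. Position $j$ holds a random bit $a_j$ and
publishes its share of the string number $a_j$. If we \emph{define} $x_i$ as the majority
of the $a_j$, then exactly the right string is revealed.

The two syndromes must be published too, and their order must not betray $x_i$. So each
of them is broken into local pieces, and each pair of pieces is published in an order given
by its own random bit. These bits and the $a_j$ are disclosed only up to a simultaneous
complement. The observer can then sort all pieces into a ``majority'' string and a
``minority'' string, but does not learn which of the two is string number $0$. The random
order of a single pair is the point-and-permute device of garbled circuits \cite{BMR90}.

Let $f$ and $T$ be as in Section~\ref{sec:labels}, and put
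$$M=(17nT)^2,\qquad K=2M-1,\qquad h=M-2T.$$
Consider a grid with $R=T+nh$ rows and $J=nK$ columns. Every row and every column has an
owner in $\{1,\ldots,n\}$. Row $t\le T$ is owned by $o(t)$. The other rows are \emph{check rows},
$h$ for each owner, and for them we set $L^0_t=L^1_t=0$. Each owner has $K$ columns.
A cell is a \emph{junction} if its row and its column have the same owner.

\begin{definition}\label{def:grid}
The \emph{grid function} $g$ of $f$ is defined as follows. Its input $s$ consists of the
string $\rho$ and, for each cell $(t,j)$:
\begin{itemize}
\item a \emph{row sign} $\alpha_{t,j}$ and a \emph{column sign} $\beta_{t,j}$;
\item bits $Q^0_{t,j},Q^1_{t,j}$ and, if $j\ge2$, bits $P^0_{t,j},P^1_{t,j}$;
\item if the cell is a junction, a bit $A_{t,j}$.
\end{itemize}
Set $A_{t,j}=0$ outside junctions, $P^b_{t,1}=L^b_t$ and $P^b_{t,J+1}=0$. For $b\in\F_2$ define
the \emph{defects}
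$$X^b_{t,j}=P^b_{t,j}+P^b_{t,j+1}+A_{t,j}Q^b_{t,j},\qquad
Y^b_{t,j}=Q^b_{t,j}+Q^b_{t+1,j}\quad(t<R).$$
Cell $(t,j)$ outputs the following, where $\alpha=\alpha_{t,j}$ and $\beta=\beta_{t,j}$:
\begin{itemize}
\item the \emph{links}, namely $\alpha+\alpha_{t,j+1}$ if $j<J$, and $\beta+\beta_{t+1,j}$ if $t<R$,
and $\alpha+\beta$ if the cell is a junction in the first row or the first column of its owner;
\item the bit $A_{t,j}$, if the cell is a junction;
\item the ordered pair $(X^{\alpha}_{t,j},X^{\alpha+1}_{t,j})$ and, if $t<R$, the ordered pair
$(Y^{\beta}_{t,j},Y^{\beta+1}_{t,j})$;
\item the \emph{share} $Q^{\beta}_{1,j}$, if $t=1$.
\end{itemize}
The \emph{argument} of $s$ is the string $x(s)\in\{0,1\}^n$ whose $i$-th bit is the majority
of the signs $\beta_{1,j}$ over the $K$ columns $j$ owned by $i$.
\end{definition}

One may think of $P$ as written on the left side of a tile and of $Q$ on its top side. The
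defects measure how far the tiles are from forming a proper tiling. Note that $g$ never
computes $x(s)$.

The function $g$ is planar. Indeed, a cell has at most $7$ inputs and $9$ outputs, and its
outputs read only the cell itself, its right and lower neighbours and, in the first column,
two labels. We place $\rho_k$ in the leftmost cell of the first row of group $k$, at constant
distance from all labels that depend on it. The constants depend only on $d$, and $g$ is
uniform whenever $f$ is.

\begin{theorem}\label{thm:weak}
If $f$ is a one-way function of constant output locality, then its grid function $g$ is
weakly one-way. More precisely, every adversary fails to invert $g$ with probability at least
$1/4$ for all large $\lambda$.
\end{theorem}

\begin{proof}
We begin with three lemmas that hold for every $f$, one-way or not. Write $x=x(s)$.

Assign each row sign to the owner of its row, and each column sign to the owner of its
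column. The links join the signs of owner $i$ into a tree. Indeed, each row and each column
is a path, the first row of $i$ is joined to all columns of $i$, and the first column of $i$
is joined to all its other rows. Hence every assignment of values to the links comes from
exactly two assignments to these signs, and they are complementary. Since $K$ is odd, they
give opposite values of $x_i$. We conclude that
\begin{equation}\label{eq:signs}
\begin{array}{l}
\text{the signs are in bijection with the pairs $(x,\text{links})$, and}\\
\text{for each sign $\theta$ of owner $i$, the bit $\theta+x_i$ is a function of the links.}
\end{array}
\end{equation}
This function is easy to compute: take the one of the two assignments that has majority $0$.
In particular, the links determine the set
$$S_i=\{\,j:\ \text{column $j$ is owned by $i$ and }\beta_{1,j}=x_i\,\},\qquad |S_i|\ge M.$$
Let $\bar S_i$ be the set of the other columns of $i$.

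For a quantity in a row or a column of owner $i$, let the superscript $+$ stand for $x_i$ and
the superscript $-$ for $x_i+1$. This is consistent in the product $A_{t,j}Q_{t,j}$, because
$A_{t,j}=0$ unless the two owners agree. The labels $L^+_t$, $t\le T$, form the string $L(x,\rho)$.
Put
$$q^\pm_j=Q^\pm_{1,j},\qquad \sigma^\pm_t=L^\pm_t+\sum_jA_{t,j}\,q^\pm_j .$$
Let $N$ be the list of all $Y^\pm_{t,j}$ and all $X^\pm_{t,j}$ with $j\ge2$.

\begin{lemma}\label{lem:coords}
The map $s\mapsto(x,\mathrm{links},A,\rho,q^+,q^-,N)$ is a bijection between binary strings of
the same length. Moreover, $g(s)$ and the tuple
\begin{equation}\label{eq:view}
\Bigl(\mathrm{links},\ A,\ N,\ \sigma^+,\ \sigma^-,\
(q^+_j)_{j\in\bigcup S_i},\ (q^-_j)_{j\in\bigcup\bar S_i}\Bigr)
\end{equation}
can be computed from each other in polynomial time.
\end{lemma}

\begin{proof}
By \eqref{eq:signs}, $x$ and the links can be arbitrary and determine the signs. Given these
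and $A,\rho,q^\pm$, the list $N$ can be arbitrary and determines the rest of $s$: the $Y^\pm$ give
the $Q^\pm$ from top to bottom, and then the $X^\pm$ give the $P^\pm$ from right to left.
This proves the first claim.

By \eqref{eq:signs}, the links tell for each published pair whether its order is $(+,-)$ or
$(-,+)$. The share in column $j$ is $q^+_j$ if $j\in S_i$ and $q^-_j$ if $j\in\bar S_i$. So $g(s)$ is
equivalent to \eqref{eq:view} with the defects $X^\pm_{t,1}$ in place of $\sigma^\pm_t$. Now sum
the defects along row $t$ and substitute $Q^\pm_{t,j}=q^\pm_j+\sum_{t'<t}Y^\pm_{t',j}$. We get
$$X^\pm_{t,1}+\sum_{j\ge2}X^\pm_{t,j}=\sigma^\pm_t+\sum_jA_{t,j}\sum_{t'<t}Y^\pm_{t',j}.$$
Thus, given $A$ and $N$, the bits $X^\pm_{t,1}$ and $\sigma^\pm_t$ determine each other.
\end{proof}

In particular, for uniform $s$ the seven components in Lemma~\ref{lem:coords} are uniform and
independent. Call an output of $g$ \emph{good} if, for every $i$, the submatrix of $A$ on the
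check rows of $i$ and the columns $\bar S_i$ has linearly independent columns. This depends only
on the links and on $A$. Below we use the fact that $k$ uniform vectors in $\F_2^\ell$ are linearly
dependent with probability less than $2^{k-\ell}$.

\begin{lemma}\label{lem:decode}
For uniform $s$, the output $g(s)$ is good with probability at least $1/2$, independently of
$x(s)$. There is a polynomial-time algorithm $\Dec$ such that $\Dec(g(s))=f(x(s))$ for
\emph{every} $s$ with good $g(s)$.
\end{lemma}

\begin{proof}
Independence follows from Lemma~\ref{lem:coords}. Since $\binom Kk2^{-K}\le K^{-1/2}$ for all $k$,
the size $|S_i|$ takes each value with probability at most $2K^{-1/2}$. As $K\ge(24nT)^2$,
$$\Pr\bigl[\,|S_i|<M+3T\,\bigr]\le 6T/\sqrt K\le 1/(4n).$$
If $|S_i|\ge M+3T$, then $|\bar S_i|\le M-3T=h-T$. The columns in question are then dependent with
probability less than $2^{-T}\le1/(4n)$. A union bound over $i$ gives the probability $1/2$.

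To decode, compute \eqref{eq:view}. For a check row $t$ of owner $i$ we have
$$\sum_{j\in\bar S_i}A_{t,j}\,q_j^+=\sigma^+_t+\sum_{j\in S_i}A_{t,j}\,q^+_j,$$
and the right-hand side is known. For a good output these equations determine the missing
$q^+_j$. Then $L^+_t=\sigma_t^++\sum_jA_{t,j}q^+_j$ is known for every $t$. This is $L(x,\rho)$,
which gives $f(x)$ by Lemma~\ref{lem:labels}.
\end{proof}

\begin{lemma}\label{lem:sim}
There is a polynomial-time randomized algorithm $\Sim$ such that, for every $x$, the distribution
of $g(s)$ conditioned on $x(s)=x$ is within statistical distance $2^{-n}$ of $\Sim(f(x))$.
\end{lemma}

\begin{proof}
Given $f(x)$, the simulator samples $L^+$ by Lemma~\ref{lem:labels}. It chooses the links, $A$,
$N$, $q^+$, $q^-$ and $\sigma^-$ uniformly and independently, computes $\sigma^+$ from $L^+$, $A$
and $q^+$, and converts the resulting tuple \eqref{eq:view} into an output of $g$.

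In the real and the simulated tuple, everything except $\sigma^-$ has the same joint distribution.
Owner $i$ has at most $h+T=M-T$ rows, while $|S_i|\ge M$. Hence, except with probability
$n2^{-T}\le2^{-n}$ over the links and $A$, for every $i$ the submatrix of $A$ on the rows of $i$ and
the columns $S_i$ has linearly independent rows. Fix such links and such $A$. For the rows $t$ of
owner $i$ we have
$$\sigma^-_t=\Bigl(L^-_t+\sum_{j\in\bar S_i}A_{t,j}\,q_j^-\Bigr)+\sum_{j\in S_i}A_{t,j}\,q^-_j.$$
The bits $q^-_j$, $j\in S_i$, occur nowhere else in \eqref{eq:view}. By the independence of the rows,
the last sums form a uniform vector. These vectors, for different $i$, are independent of each other
and of $\rho$, $N$, $q^+$ and the published part of $q^-$. So the real $\sigma^-$ is uniform and
independent of the rest of \eqref{eq:view}, as in the simulation.
\end{proof}

Now suppose that an adversary $I$ inverts $g$ with probability more than $3/4$. By
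Lemma~\ref{lem:decode}, with probability at least $1/4$ the output $g(s)$ is good and $s'=I(g(s))$
satisfies $g(s')=g(s)$. In this case $g(s')$ is good too, so
$$f(x(s'))=\Dec(g(s'))=\Dec(g(s))=f(x(s)).$$
To invert $f$ on $y=f(x)$, we compute $s'=I(\Sim(y))$ and return $x(s')$. Since $x(s)$ is uniform,
Lemma~\ref{lem:sim} shows that for uniform $x$ the pair $(x,\Sim(f(x)))$ is within distance $2^{-n}$
of $(x(s),g(s))$. Therefore we succeed with probability at least $1/4-2^{-n}$. As $f$ is one-way,
this can happen only for finitely many $\lambda$.
\end{proof}

\begin{remark}
The matrix $A$ is a part of the input, and each of its entries is used in one cell only. So the
construction needs neither an explicit code nor advice.
\end{remark}

\section{A complete one-way function based on cellular automata}\label{sec:complete}

We now remove the dependence on $f$ by means of Levin's enumeration \cite{Lev87}.

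\begin{definition}
The \emph{cellular automaton function} (CAF) with parameter $\lambda$ is defined as follows.
\begin{itemize}
\item For all $i,k\le\lambda$, run the $i$-th Turing machine on $1^k$ for $\lambda$ steps.
  \begin{itemize}
  \item If it outputs a description of a function of output locality $4$ with at most $\lambda$
  inputs and outputs, let $f_{i,k}$ be this function.
  \item Otherwise, let $f_{i,k}$ be the identity on one bit.
  \end{itemize}
\item Let $F_\lambda$ be the product of all $f_{i,k}$ on independent inputs.
\item CAF is the product of $\lambda$ copies of the grid function of $F_\lambda$, placed side by side.
\end{itemize}
\end{definition}

CAF is uniform and planar. Since $d=4$ is fixed, its input locality, its output locality and the
alphabet of the corresponding automaton are absolute constants.

\begin{theorem}\label{thm:complete}
The following statements are equivalent.
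\begin{enumerate}
\item There is a uniform one-way function of constant output locality.
\item There is a uniform one-way function of constant input and output locality.
\item There is a uniform planar one-way function.
\item CAF is one-way.
\end{enumerate}
They all hold if there is a one-way function in uniform $\NC^1$ or in logarithmic space.
Statements 1--3 are also equivalent with the word ``uniform'' removed.
\end{theorem}

\begin{proof}
The implications $4\Rightarrow3\Rightarrow2\Rightarrow1$ are immediate. Assume 1. By
Proposition~\ref{prop:known}(1), there is a uniform one-way family $(f_k)$ of output locality $4$.
Let the $i$-th machine produce $f_k$ in at most $k^c$ steps, where $c\ge1$ is an integer so large that
$k^c$ also bounds the input and output lengths for $k\ge2$. For large $\lambda$ and
$k=\lfloor\lambda^{1/c}\rfloor$ we have $f_{i,k}=f_k$.

An inverter for $F_\lambda$ gives an inverter for $f_k$ with the same success probability, because we
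can sample the other components ourselves. Since $\lambda<(k+1)^c$, the family $F$ is one-way. By
Theorem~\ref{thm:weak} and Proposition~\ref{prop:known}(3), so is CAF.

The claim about $\NC^1$ and logarithmic space follows from Proposition~\ref{prop:known}(1). In the
non-uniform case, we take $\lambda$ copies of the grid function of the given function itself.
\end{proof}

\begin{remark}
The dimension two is optimal. A function that is local on a line can be inverted in polynomial time
by dynamic programming.
\end{remark}

\section{Pseudorandom generators and encryption based on the grid function}\label{sec:more}

We need two tools. The first says that a linear map can be applied to a planar function at no cost
in locality. It is the encoding of linear maps from \cite{AIK09,AIK10} (see also \cite{Ghe26}), in a
form suited to our layout.

\begin{lemma}\label{lem:linear}
Let $\Phi(s)=(\Phi_0(s),v(s))$ be planar. Suppose that the bits of $v$ fall into two classes, so that
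every grid column contains $O(1)$ bits of the first class and every grid row contains $O(1)$ bits of
the second class. Let $\Lambda$ be a binary matrix of polynomial size. Then there are a planar function
$\Phi'(s,w)$ and an invertible linear map $B$ such that, for every $s$ and for uniform $w$, the string
$\Phi'(s,w)$ is distributed as
$$B\bigl(\Phi_0(s),\ \Lambda v(s),\ U\bigr),\qquad |U|=|w|.$$
Both can be constructed in polynomial time from $\Phi$ and $\Lambda$.
\end{lemma}

\begin{proof}
We first draw a linear circuit for $\Lambda v$ on top of the grid, allowing wires to cross. Number the
rows and columns of the grid from $1$. A bit of the first class travels straight up to row $0$. A bit
of the second class in row $t$ travels left to column $-t$ and then up to row $0$. All wires continue
upwards. For each row of $\Lambda$, a separate horizontal wire above the grid adds up the appropriate
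bits. Subdivide the wires by identity gates. Now each cell contains $O(1)$ gates, and each gate is a sum
of $O(1)$ gates or bits of $v$ at distance at most $1$.

Give each gate $e$ a fresh input bit $w_e$. Let $\delta_e$ be the sum of $w_e$ and the arguments of $e$,
where an argument that is a gate $e'$ is replaced by $w_{e'}$. The function $\Phi'$ outputs $\Phi_0$, all
$\delta_e$, and $w_e$ for the output gates $e$. It is planar. For fixed $s$, the map $w\mapsto\delta$ is
triangular and hence bijective, so $\delta$ is uniform. By induction on $e$, the bit $w_e$ equals the true
value of the gate plus a fixed linear function of $\delta$. This defines $B$.
\end{proof}

The second tool is a hard bit of the grid function. Let $a=a(s)$ be the sign $\beta_{1,j}$ in the first
column $j$ of owner $1$. By \eqref{eq:signs}, the bit $a+x_1$ can be computed from $g(s)$. We write
$\approx$ for computational indistinguishability.

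\begin{lemma}\label{lem:bit}
If $(f(x),x_1)\approx(f(x),U)$ for uniform $x$, then $(g(s),a)\approx(g(s),U)$ for uniform $s$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sim} and the assumption,
$$(g(s),x_1)\approx(\Sim(f(x)),x_1)\approx(\Sim(f(x)),U)\approx(g(s),U).$$
It remains to add the public bit $a+x_1$ to the second component.
\end{proof}

\begin{theorem}\label{thm:prg}
If there is a one-way function in $\NC^1$, then there is a non-uniform planar pseudorandom generator.
\end{theorem}

\begin{proof}
We follow the entropy counting of \cite{Gol90,HILL99}. By Proposition~\ref{prop:known}(2), taking four
parallel copies, there is a generator $G:\{0,1\}^k\to\{0,1\}^{k+4}$ of output locality $4$. Let
$f(x_1,u,v)$ equal $G(u)$ if $x_1=0$ and $v\in\{0,1\}^{k+4}$ if $x_1=1$. This function has output locality
$6$ and satisfies the assumption of Lemma~\ref{lem:bit}. Testing whether $f(x)$ lies in the image of $G$
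predicts $x_1$ with error at most $1/32$. By Fano's inequality, the Shannon entropy $\Ent(x_1\mid f(x))$ is
less than $1/2$. Let $g$ be the grid function of $f$. By Lemma~\ref{lem:decode},
\begin{equation}\label{eq:gap}
\Ent(a\mid g(s))=\Ent(x_1\mid g(s))\le\Pr[\text{not good}]+\tfrac12\Pr[\text{good}]\le\tfrac34 .
\end{equation}

Split $g(s)$ into $(Z,V)$, where $V$ consists of the shares and the pairs of defects $X$ in the first
column. The string $Z$ consists of the links, $A$, and the list $N$ reordered according to the links, so
it is uniform. Let $W$ consist of $\rho$ and the bits $\beta_{1,j},Q^0_{1,j},Q^1_{1,j}$ for all $j$. The pair
$(Z,W)$ determines $s$, by the proof of Lemma~\ref{lem:coords}. Put $\nu=|s|$, $e_1=\Ent(V\mid Z)$ and
$e_2=\Ent(W\mid Z,V,a)$. The chain rule and \eqref{eq:gap} give
\begin{equation}\label{eq:count}
|Z|+e_1+e_2=\nu-\Ent(a\mid g(s))\ \ge\ \nu-\tfrac34 .
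\end{equation}

Take $\tau=\nu^3$ independent inputs, and let $\vec Z,\vec V,\vec W,\vec a$ be the concatenations of the
corresponding values. Put $\ell_i=\max\bigl(0,\lfloor\tau(e_i-\frac1{10})\rfloor\bigr)$ for $i=1,2$.

\begin{lemma}\label{lem:extract}
There are matrices $\Lambda_1,\Lambda_2$ with $\ell_1,\ell_2$ rows such that $(\vec Z,\Lambda_1\vec V)$ is
$2^{-\Omega(\nu)}$-close to $(\vec Z,U)$, and $(\vec Z,\vec V,\vec a,\Lambda_2\vec W)$ is
$2^{-\Omega(\nu)}$-close to $(\vec Z,\vec V,\vec a,U)$.
\end{lemma}

\begin{proof}
We treat $\Lambda_1$; the argument for $\Lambda_2$ is the same. We may assume $\ell_1>0$. The pair $(Z,V)$ is
a function of $\nu$ uniform bits, so the random variable $-\log_2\Pr[V\mid Z]$ lies in $[0,\nu]$. Its mean is
$e_1$. By Hoeffding's inequality, the sum of $\tau$ independent copies is less than $\tau(e_1-\frac1{20})$ with
probability at most $\exp(-\nu/200)$. So, at a cost of $2^{-\Omega(\nu)}$ in statistical distance, $\vec V$ has
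min-entropy at least $\tau(e_1-\frac1{20})-1$ given $\vec Z$. Apply Proposition~\ref{prop:known}(4) and fix a
matrix that is at least as good as the average.
\end{proof}

Consider the function
$$G'(\vec s\,)=(\vec Z,\ \Lambda_1\vec V,\ \vec a,\ \Lambda_2\vec W).$$
By \eqref{eq:count}, its output has at least $\tau(\nu-\frac34+1-\frac15)-2>\tau\nu$ bits, so it stretches its
input. To see that the output is pseudorandom, replace three components by uniform strings, in turn:
$\Lambda_2\vec W$ by Lemma~\ref{lem:extract}, then $\vec a$ by Lemma~\ref{lem:bit} and a hybrid argument, and then
$\Lambda_1\vec V$ by Lemma~\ref{lem:extract}. The remaining component $\vec Z$ is uniform.

Finally, place the $\tau$ grids along a diagonal, so that they occupy disjoint rows and disjoint columns. All
bits of $V$ and $W$ lie in the first row or the first column of their grid, so Lemma~\ref{lem:linear} applies
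with $v=(\vec V,\vec W)$. It lengthens the input and the output of $G'$ by the same amount and preserves
pseudorandomness.
\end{proof}

\begin{theorem}\label{thm:pke}
Suppose that there is a semantically secure public-key encryption scheme for one-bit messages in which, for
some constant $d$ and every public key, encryption is a function of output locality $d$, constructible from
the key in polynomial time. Then there is such a scheme in which encryption is a planar function of the message
and the random bits.
\end{theorem}

By \cite{AIK06}, the assumption holds if some scheme has encryption in $\NC^1$. As usual, we allow a negligible
probability of decryption error.

\begin{proof}
We keep the key generation. For a given public key, let $f(x)$ be the encryption of $x_1$ with the other bits of
$x$ as randomness, and let $g$ be its grid function. To encrypt a bit $b$, choose $s_1,\ldots,s_\lambda$ uniformly
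and compute
$$\bigl(g(s_k),\ b+a(s_k)\bigr)_{k\le\lambda}.$$
Except with probability $2^{-\lambda}$, some $g(s_k)$ is good. The receiver then obtains $f(x(s_k))$ by
Lemma~\ref{lem:decode}, decrypts $x_1(s_k)$, and computes $a(s_k)$ and $b$. The proof of Lemma~\ref{lem:bit} remains
valid when the public key is given to the distinguisher. So the bits $a(s_k)$ are indistinguishable from a one-time
pad, and the scheme is secure.

Place the grids along a diagonal and apply Lemma~\ref{lem:linear} with $v=(b,a(s_1),\ldots,a(s_\lambda))$. The new
ciphertext is planar. It can be sampled from the old one and converted back to it, so correctness and security
are preserved.
\end{proof}

\section{Complete one-way functions and randomized encodings}

It is instructive to see why the two obvious approaches fail.

\begin{enumerate}
\item \emph{Check a protocol instead of computing it.} Checking is local, but a random array is almost never a valid
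protocol; this difficulty is discussed in \cite[Section 7]{KN08}. For linear computations one can publish the defects,
as in Lemma~\ref{lem:linear}, and the observer can correct for them. For nonlinear computations the defects get
multiplied by secret values, and the computed function changes.

\item \emph{Keep the argument among the inputs.} Suppose that $x_1$ influences only $c$ bits of an encoding. Then an
encoding of $f(0,w)$ gives a list of $2^c$ strings, one of which encodes $f(1,w)$. This is impossible already for
$f(x_1,w)=x_1\cdot w$ with a long $w$, because an encoding of $f(0,w)$ must hide $w$. The lower bound of \cite{AIK09}
rests on this kind of sensitivity.
\end{enumerate}

The grid function publishes defects only for linear computations. It deals with the second difficulty by leaving a gap
between the two values of a bit. To change $x_i$ one has to pass through inputs whose majority is too narrow for
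decoding, and the revealed labels fade out gradually on the way. The majority of $K$ random bits typically has a margin
of about $\sqrt K$, so a polynomial $K$ leaves room for all the labels. The inputs inside the gap are lost. As in
\cite{Lev03,KN08}, this does no harm, because the output shows whether the input is one of them.

\section{Discussion and further work}

We have shown that one-way functions in $\NC^0$ exist if and only if planar ones do, and that one planar function is
complete for this class. Our grid is polynomially larger than the original function and we made no attempt to minimize
the constants, so the code-based constructions of \cite{AIK09} have smaller locality. The generator of
Theorem~\ref{thm:prg} uses two matrices as advice, and it would be good to make it uniform.

Two larger questions remain. First, the rule of our automaton depends on the position of the cell, and for CAF the
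pattern of rules is obtained by enumerating Turing machines. We do not know whether a single translation-invariant rule,
applied once to a uniformly random configuration, can be complete. Second, we do not know whether an arbitrary one-way
function yields one in $\NC^0$. By Theorem~\ref{thm:complete}, in the uniform setting this is the same as asking whether
CAF is complete for all one-way functions.

\end{document}
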